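\documentclass[draftclsnofoot,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ps}{\mathtt{P_s}}
\newcommand{\TC}{\mathtt{TC}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{Feder's Law and the High-SIR Transmission Capacity of CSMA Networks with General Fading and Node Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Under carrier sense multiple access (CSMA), a node defers only to nodes that actually transmit. The transmitters therefore form a random sequential adsorption (RSA) packing. This process is hard to analyze, and outage calculations usually replace it by the sparser Mat\'ern type II process. For the protocol itself, the high-SIR regime corresponds to the approach of RSA to its jamming limit. Feder, Pomeau and Swendsen predicted in 1980--81 that in dimension $d$ the density at time $t$ falls short of its limit by a constant times $t^{-1/d}$, and that the pair correlation of the jammed packing diverges logarithmically at contact. We prove both laws for every $d\ge2$. The first is proved with a power-saving error term, and also for general local statistics. We then obtain the high-SIR outage probability and transmission capacity of CSMA under general fading, without the Mat\'ern approximation. The leading constant is the same for all stationary ergodic node distributions. For Poisson nodes, Feder's law gives the next term as well.
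\end{abstract}

\section{Introduction}
The number of links that can share a wireless channel depends on where the concurrent transmitters are, and the medium access control (MAC) protocol decides this. ALOHA selects nodes independently, so that Poisson nodes yield Poisson transmitters. CSMA keeps the transmitters apart. Every node draws a random back-off time, and when that time expires it transmits unless it hears a transmission in progress. Whether a node transmits then depends on whether its neighbors do, which depends on their neighbors, and so on without a bound on the range.

The same rule is known in statistical physics as random sequential adsorption, or random parking. Balls arrive at random positions, and a ball is kept if it overlaps no ball kept earlier. A large sensing radius, which is what a small outage probability requires, corresponds to running this process for a long time. The high-SIR analysis of CSMA thus leads to a classical question: how does RSA approach the jammed state, in which no further ball fits?

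In this paper we answer that question in every dimension $d\ge2$, and use the answer to find the outage probability and the transmission capacity (TC) of CSMA in the plane.

\subsection{Background and Related Work}
Ganti, Andrews and Haenggi \cite{GAH} studied the success probability $\Ps$ of a typical link as the transmitter density $\eta$ tends to zero, in the form $1-\Ps\sim\gamma\eta^\kappa$. They showed that $1\le\kappa\le\alpha\nu/2$ for a broad class of protocols, where $\alpha$ is the path loss exponent and $\nu$ depends on the fading. They obtained $\kappa=\alpha\nu/2$ for CSMA modeled by the Mat\'ern type II process, in which a node also defers to neighbors that remain silent. This model is standard \cite{BB,Haenggi}, because its product densities are explicit. The rule in which only transmitters are heard is Mat\'ern's type III process \cite{Matern,MHW}. It was studied as a model of CSMA by simulation in \cite{BC}, and through differential equations for its generating functional in \cite{NB}.

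On the line, RSA was solved by R\'enyi \cite{Renyi}. His solution uses the fact that an accepted interval splits the line into two independent halves. In the plane, Feder \cite{Feder} observed numerically that the density approaches its limit like $t^{-1/2}$. Pomeau \cite{Pomeau} and Swendsen \cite{Swendsen} gave a heuristic derivation of the rate $t^{-1/d}$, now called \emph{Feder's law}, and of a logarithmic divergence of the pair correlation at contact. They assumed that at late times the free space consists of small isolated holes whose sizes have a regular distribution near zero. These laws are standard tools of the subject \cite{Evans}, and they are supported by simulations in several dimensions \cite{ZT}.

The rigorous theory for $d\ge2$ includes the existence of the jamming density \cite{Penrose} and central limit theorems at finite time \cite{PY}. The closest earlier work is that of Schreiber, Penrose and Yukich \cite{SPY}, who proved exponential stabilization and a central limit theorem at jamming. These results do not identify the rate of approach to jamming. We know of no earlier proof of either law in any dimension $d\ge2$.

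\subsection{Overview of Contributions and Organization}
Let $\rho(t)$ be the RSA density at time $t$, with exclusion distance $1$, and let $\rho_\infty$ be its limit. The paper makes the following contributions.
\begin{enumerate}
\item We prove Feder's law. For every $d\ge2$ there are $b_1>0$ and $c>0$ such that
\[
\rho_\infty-\rho(t)=b_1t^{-1/d}+O(t^{-1/d-c}),\qquad t\to\infty .
\]
An expansion of the same form holds for every bounded local Lipschitz statistic.
\item We prove the Pomeau--Swendsen law. The second-order product density of the jammed packing at distance $1+\delta$ is asymptotic to a positive constant times $\log(1/\delta)$.
\item For CSMA with general fading and any stationary ergodic node distribution, we show that $1-\Ps\sim\gamma\eta^{\alpha\nu/2}$. The constant $\gamma$ is a moment of the jammed packing and does not depend on the node distribution. This determines the TC as the outage constraint tends to zero.
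\item For Poisson nodes, we obtain the second term of the transmitter density, the outage probability and the TC.
\end{enumerate}
The constants are not evaluated in closed form, and we do not optimize $c$.

The main tool is a bound that treats the exclusion distance as an unknown parameter, and dominates the laws of the packing for all its values by one measure of small mass. This adapts the maximum-likelihood envelope of Shtarkov \cite{Shtarkov} from universal coding. Averaging over a parameter to control near-degeneracies is in the spirit of Wegner's estimate \cite{Wegner}. We also use causal chains as in \cite{Penrose,PY}, and saturated regions as barriers as in \cite{SPY}.

Section \ref{sec:model} describes the model. Feder's law is presented in Section \ref{sec:feder} and the contact law in Section \ref{sec:contact}. Sections \ref{sec:outage} and \ref{sec:tc} treat the outage probability and the TC. The longer proofs are in the appendices, and Table \ref{tab:not} lists the notation.

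\begin{table}
\centering
\begin{tabular}{|l|l|}
\hline
Symbol & Description\\ \hline
$\Phi$, $\Phi_a$ & nodes, and CSMA transmitters for sensing radius $a$\\
$\eta$ & density of $\Phi_a$\\
$\Pi_t$ & Poisson arrivals up to time $t$\\
$\Xi^r_t$ & points accepted by time $t$, with exclusion distance $r$\\
$A^r_t$ & free set at time $t$\\
$D_X(z)$ & distance from $z$ to the set $X$\\
$B(z,u)$, $B(u)$ & open balls of radius $u$ around $z$ and around the origin $o$\\
$S_L$ & the shell $\{z:L\le\|z\|\le L+2\}$\\
$J$, $Q$ & the interval $[1,2]$ and the ball $B(1/3)$\\
$|A|$ & volume of $A$\\
$\E^{!o}$ & reduced Palm expectation\\
$C$, $c$ & positive constants that may change from line to line\\ \hline
\end{tabular}
\caption{Notation}
\label{tab:not}
\end{table}

\section{System Model and Metrics}\label{sec:model}
The nodes form a simple, stationary and ergodic point process $\Phi\subset\R^2$ of unit density. They carry i.i.d.\ back-off times, uniform on $[0,1]$. Given a sensing radius $a$, the transmitter set $\Phi_a\subset\Phi$ obeys the CSMA rule: a node belongs to $\Phi_a$ if and only if no member of $\Phi_a$ with a smaller back-off time lies within distance $a$. As in \cite{GAH}, sensing is not affected by fading.

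The rule determines $\Phi_a$ whenever there is no infinite sequence of neighboring nodes with decreasing back-off times. This holds, for example, for a Poisson point process (PPP) and for lattices. In general, $\Phi_a$ may be any solution of the rule that is jointly stationary with the marked nodes. Its density is $\eta=\eta(a)$.

\subsection{Success Probability and Transmission Capacity}
We use the link model of \cite{GAH}. The path loss is $\ell(x)=\|x\|^{-\alpha}$ or $\ell(x)=(1+\|x\|^\alpha)^{-1}$, with $\alpha>2$. The typical transmitter is at $o$ and its receiver is at $Re$, where $e$ is a uniform unit vector. For an SIR threshold $\theta>0$,
\[
\Ps=\P^{!o}\big(\mathtt W\,\ell(R)>\theta\,\mathtt I\big),\qquad
\mathtt I=\sum_{x\in\Phi_a}\mathtt H_x\,\ell(x-Re).
\]
The signal fading $\mathtt W$, the i.i.d.\ interferer fading variables $\mathtt H_x$, the direction $e$ and the transmitter set are independent. The fading variables are nonnegative and satisfy:
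\begin{description}
\item[A.1] $\P(\mathtt W\le x)=c_0x^\nu+O(x^{\nu+1})$ as $x\to0$, with $c_0>0$ and an integer $\nu\ge1$.
\item[A.2] $0<\E[\mathtt H^{\nu+1}]<\infty$.
\end{description}
These conditions cover Rayleigh, Rician and integer Nakagami-$m$ fading, and receive beamforming. For an outage constraint $\epsilon$, the TC is
\[
\TC(\epsilon)=(1-\epsilon)\sup\{\eta(a):a>0,\ \Ps>1-\epsilon\}.
\]

\subsection{Random Sequential Adsorption}
Let $d\ge2$, and let $\Pi$ be a unit-rate PPP of arrivals in $\R^d\times(0,\infty)$. We write $\Pi_t$ for the arrivals up to time $t$, and also for their positions. Given $r\in J=[1,2]$, an arrival is accepted if its distance from every previously accepted point exceeds $r$. Let $\Xi^r_t$ be the set accepted by time $t\le\infty$. The \emph{free set} is the open set
\[
A^r_t=\{z:D_{\Xi^r_t}(z)>r\}.
\]
No point of $\Pi_t$ lies in $A^r_t$. We omit $r$ when $r=1$. A set is \emph{separated} if its mutual distances exceed $1$.

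A \emph{chain} is a sequence of arrivals with increasing times and consecutive distances at most $2$. The \emph{ancestors} of $B(L)$ at time $s$ are the members of chains in $\Pi_s$ that end in $B(L)$. The expected number of such chains with $n$ members is
\begin{equation}\label{eq:chain}
|B(L)|\,|B(2)|^{n-1}\frac{s^n}{n!}\le |B(L)|\,2^{-n}\qquad\text{for }n\ge C_1s,
\end{equation}
where $C_1=C_1(d)$. The ancestors are therefore finite in number, and they determine $\Xi_s^r\cap B(L)$ for all $r\in J$ at once. Rescaling space and time gives
\begin{equation}\label{eq:scale}
\Xi^r_t\overset{\rm law}{=}r\,\Xi_{r^dt}.
\end{equation}
Likewise, if $\Phi$ is a planar PPP, then
\begin{equation}\label{eq:csma}
\Phi_a\overset{\rm law}{=}a\,\Xi_{a^2},\qquad \eta=a^{-2}\rho(a^2),
\end{equation}
where $\rho(t)$ is the density of $\Xi_t$. The \emph{jammed packing} is $\Xi_\infty$, and its density is $\rho_\infty$.

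\begin{definition}[Local statistic]
Let $G$ be a bounded measurable function on the separated sets that have no point in $B(1)$. We call $G$ a local statistic if $G(X)$ depends only on $X\cap B(L_G)$ for some $L_G<\infty$, and changes by at most $C\xi$ when each point of $X$ is moved by at most $\xi$.
\end{definition}
For such a function, put
\[
\phi_G(t)=\E\big[\one(o\in A_t)\,G(\Xi_t)\big].
\]
Points are accepted at unit rate in the free set. Hence $\int_t^\infty\phi_G$ is the mean sum of $G$, per unit volume, over the neighborhoods found on arrival by the points accepted after time $t$. For $G=1$ it equals $\rho_\infty-\rho(t)$.

\section{The Approach to Jamming}\label{sec:feder}
We first recall the heuristic of \cite{Pomeau,Swendsen}. Consider a small free hole bounded by $d+1$ spheres. It is nearly a simplex. If its inradius is $h$, its volume is about $vh^d$, where $v$ depends on its shape. If the hole is isolated, it survives until time $t$ with probability about $e^{-tvh^d}$. If $h$ is roughly uniform near zero, the density of surviving holes is then proportional to
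\[
\int_0^\infty e^{-tvh^d}\,dh=\Gamma(1+1/d)\,(tv)^{-1/d}.
\]
The first theorem confirms this prediction.

\begin{theorem}[Feder's law]\label{thm:feder}
Let $d\ge2$. For every local statistic $G$ there are $b_G\in\R$ and $c>0$ such that
\[
\int_t^\infty\phi_G(u)\,du=b_G\,t^{-1/d}+O(t^{-1/d-c}),\qquad t\to\infty .
\]
Moreover $b_1>0$. In particular,
\[
\rho_\infty-\rho(t)=b_1t^{-1/d}+O(t^{-1/d-c}),\qquad \P(o\in A_t)\sim\frac{b_1}{d}\,t^{-1-1/d}.
\]
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:feder}.
\end{IEEEproof}

The difficulty is that holes need not be isolated. A point accepted in one hole can cut another and leave a much smaller piece, and this can happen repeatedly. Late points are also confined to tiny regions, so the hole sizes have no obvious regularity. The direct bound on the joint density of $k$ points accepted by time $t$ is $t^k$, which is far too large. The next lemma replaces these powers of $t$ by powers of $\log t$, after an average over $r$.

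\begin{lemma}[Envelope bound]\label{lem:env}
Let $L\ge3$ and $2\le s\le t$, and let $\mathcal E$ be an event determined by $\Pi_s$. Let $f(r,X)\ge0$ be a measurable function of $r$ and $X\cap B(L+2)$, such that $\int_Jf(r,X)\,dr\le\Lambda$ for every separated $X$. Then
\[
\int_J\E\big[f(r,\Xi_t^r)\,\one_{\mathcal E}\,\one(S_L\cap A_s^r=\emptyset)\big]\,dr
\le C\Lambda(\log t)^{C}\,s^{2d+2}\,\P(\mathcal E)^{1/2},
\]
where the constants depend only on $d$ and $L$.
\end{lemma}
\begin{IEEEproof}
Let $Z$ be the number of ancestors of $B(L+2)$ at time $s$. The set $\Xi^r_s\cap B(L+2)$ depends on $r$ only through comparisons of $r$ with distances between ancestors. It therefore takes at most $1+Z^2$ values. If no chain ending in $B(L+2)$ has more than $n$ members, then $Z$ is at most the number of points of $\Pi_s$ in $B(L+2+2n)$. We use this with $n=\lceil C_1s\rceil$, and treat each larger $n$ by \eqref{eq:chain} and the Cauchy--Schwarz inequality. This gives $\E Z^4\le Cs^{4d+4}$, and hence
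\begin{equation}\label{eq:few}
\E[(1+Z^2)\one_{\mathcal E}]\le Cs^{2d+2}\,\P(\mathcal E)^{1/2}.
\end{equation}

Now condition on $\Pi_s$, and let $r$ be such that $S_L$ has no free point at time $s$. From then on, the configuration $X$ in $B(L+2)$ is a Markov jump process. It gains a point $x\in B(L)$ at rate $\one(D_X(x)>r)\,dx$, and its total jump rate is
\[
V_X(r)=|\{y\in B(L):D_X(y)>r\}|.
\]
There are at most $M=M(d,L)$ jumps. Define
\[
V_X^*(x)=|\{y\in B(L):D_X(y)\ge D_X(x)\}|.
\]
If $D_X(x)>r$, then $V_X(r)\ge V_X^*(x)$. Let $X_0$ be the state at time $s$, and put $X_j=X_0\cup\{x_1,\dots,x_j\}$. The density of the event that exactly $x_1,\dots,x_k$ are added by time $t$, in this order, is at most
\begin{equation}\label{eq:env}
\prod_{j=1}^k\one\big(D_{X_{j-1}}(x_j)>r\big)\int_0^te^{-uV_{X_{j-1}}(r)}\,du
\;\le\;\prod_{j=1}^k\min\Big\{t,\frac1{V^*_{X_{j-1}}(x_j)}\Big\}.
\end{equation}
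The right side does not depend on $r$.

The set $\{x\in B(L):V_X^*(x)\le w\}$ is a nested union of superlevel sets of $D_X$, each of volume at most $w$. So it has volume at most $w$. For every $X$ it follows that
\[
\int_{B(L)}\min\{t,1/V_X^*(x)\}\,dx\le\int_0^t\min\{|B(L)|,1/u\}\,du=1+\log(t|B(L)|).
\]
Integrate the right side of \eqref{eq:env} over $x_k,\dots,x_1$ in turn, and sum over $k\le M$ and over the possible $X_0$. We obtain one measure $\mu$, of mass at most $C(1+Z^2)(\log t)^M$, that dominates the conditional law of $\Xi^r_t\cap B(L+2)$ for every $r$ under consideration. We may restrict $\mu$ to separated sets. By Fubini's theorem, $\int_J\int f(r,X)\,\mu(dX)\,dr$ is at most $\Lambda$ times the mass of $\mu$. Now apply \eqref{eq:few}.
\end{IEEEproof}

\emph{Intuition:} For a fixed configuration, the values of $r$ for which the free volume near the origin is positive but below $1/t$ fill an interval of length $O(t^{-1/d})$. Lemma \ref{lem:env} thus produces the correct power of $t$. It also shows that a sufficiently unlikely event at an early time $s$, a small power of $t$, contributes less than the main term at time $t$. We may therefore assume that the early arrivals are in general position. Appendix \ref{app:red} shows that the heuristic picture is then exact: a fixed window contains at most one hole, and this hole is nearly a simplex.

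\section{The Product Density at Contact}\label{sec:contact}
Mean interference is an integral against the second-order product density of the transmitters \cite{GAH}. Let $\rho^{(2)}(u)$ be this density for $\Xi_\infty$ at distance $u$. It vanishes for $u<1$. For $\delta>0$ define
\[
\sigma_t(\delta)=\frac1{|Q|}\,\E\sum_{y\in\Xi_t}\mathrm{area}\big(\partial B(y,1+\delta)\cap A_t\cap Q\big),
\]
where area means $(d-1)$-dimensional measure. Count each pair of $\Xi_\infty$ at the moment when its later point is accepted. Stationarity and polar coordinates give
\begin{equation}\label{eq:rho2}
d\,|B(1)|\,(1+\delta)^{d-1}\rho^{(2)}(1+\delta)=2\int_0^\infty\sigma_t(\delta)\,dt .
\end{equation}
We use the version of $\rho^{(2)}$ defined by \eqref{eq:rho2}.

\begin{theorem}[Pomeau--Swendsen law]\label{thm:contact}
For every $d\ge2$ there is $b_{\rm c}\in(0,\infty)$ such that
\[
\rho^{(2)}(1+\delta)\sim b_{\rm c}\log(1/\delta),\qquad\delta\downarrow0 .
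\]
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:contact}.
\end{IEEEproof}

\emph{Intuition:} At time $t$ the holes have density of order $t^{-1/d}$, and each has surface area of order $t^{-(d-1)/d}$. Hence $\sigma_t(\delta)$ is of order $1/t$ until $t\approx\delta^{-d}$, when the holes become narrower than $\delta$.

The Mat\'ern type II process has neither of these features. In the plane its density $(1-e^{-\pi t})/\pi$ converges exponentially fast, and its product density is bounded.

\section{Outage in CSMA Networks}\label{sec:outage}
We now take $d=2$. For a configuration $X$ of interferers, let
\[
g(X)=\E_{\mathtt H}\Big[\Big(\sum_{x\in X}\mathtt H_x\|x\|^{-\alpha}\Big)^{\nu}\Big].
\]
Put $\bar g=\E^{!o}g(\Xi_\infty)$, which is positive and finite, and define
\begin{equation}\label{eq:gamma}
\kappa=\frac{\alpha\nu}2,\qquad \gamma=c_0\Big(\frac\theta{\ell(R)}\Big)^{\nu}\frac{\bar g}{\rho_\infty^{\kappa}} .
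\end{equation}

\begin{theorem}\label{thm:outage}
Assume A.1 and A.2, and let $a\to\infty$.
\begin{enumerate}
\item For every stationary ergodic $\Phi$ of unit density,
\[
\eta\sim\rho_\infty a^{-2},\qquad 1-\Ps\sim\gamma\eta^\kappa .
\]
\item If $\Phi$ is a PPP, then
\[
\eta=\rho_\infty a^{-2}-b_1a^{-3}+O(a^{-3-c}),\qquad
1-\Ps=\gamma\eta^\kappa\big(1+\gamma_1\eta^{1/2}+o(\eta^{1/2})\big),
\]
where the real constant $\gamma_1$ is given in \eqref{eq:gamma1}.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:outage}.
\end{IEEEproof}
CSMA therefore attains the exponent found in \cite{GAH} for the type II process. Its constant is determined by the jammed packing, whatever the original node distribution.

\section{Transmission Capacity}\label{sec:tc}
The TC follows by inverting Theorem \ref{thm:outage}, once bounded sensing radii are excluded.

\begin{theorem}
Assume A.1 and A.2. For every stationary ergodic $\Phi$ of unit density,
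\[
\TC(\epsilon)\sim(\epsilon/\gamma)^{1/\kappa},\qquad\epsilon\to0 .
\]
If $\Phi$ is a PPP, then
\[
\TC(\epsilon)=\Big(\frac\epsilon\gamma\Big)^{1/\kappa}-\frac{\gamma_1}\kappa\Big(\frac\epsilon\gamma\Big)^{3/(2\kappa)}+o\big(\epsilon^{3/(2\kappa)}\big).
\]
\end{theorem}
\begin{IEEEproof}
Let $a\le a_0$. Every node is within distance $a_0$ of a transmitter, so
\[
\eta\ge\eta_0:=\frac{\P(\Phi\cap B(1)\ne\emptyset)}{\pi(a_0+1)^2}>0 .
\]
Choose $u$ with $\pi u^2/4=2/\eta_0$. The transmitters with no other transmitter within distance $u$ are the centers of disjoint discs of radius $u/2$, so they have density at most $\eta_0/2$. Thus the typical transmitter has an interferer within distance $u$ with probability at least $1/2$. By A.1 and A.2, $1-\Ps$ is bounded away from zero for $a\le a_0$.

Hence only large $a$ meet a small outage constraint. By Theorem \ref{thm:outage}, $1-\Ps\sim\gamma(\rho_\infty a^{-2})^\kappa$ and $\eta\sim\rho_\infty a^{-2}$, which gives the first claim. For a PPP, $\eta(a)$ is continuous by \eqref{eq:csma}, so it takes every small positive value. Solving $\gamma\eta^\kappa(1+\gamma_1\eta^{1/2}+o(\eta^{1/2}))=\epsilon$ gives the second claim. The factor $1-\epsilon$ is absorbed in the error term because $\kappa>1$.
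\end{IEEEproof}

\emph{Remark:} For Poisson nodes, the type II process satisfies \eqref{eq:gamma} with $\Xi_\infty$ replaced by its own limit, which has density $1/\pi$. In both limit processes, $g$ is bounded uniformly for $\alpha\ge3$, and pairs occur at distances arbitrarily close to $1$. So $\bar g^{1/\kappa}\to1$ for both as $\alpha\to\infty$, and the ratio of the two high-SIR capacities tends to $\pi\rho_\infty$. Simulations give $\pi\rho_\infty/4\approx0.547$ \cite{ZT}. With this numerical value, the type II model understates the TC by a factor of about $2.19$ for large $\alpha$.

\section{Conclusions}
We proved that random sequential adsorption of balls approaches jamming at the rate $t^{-1/d}$, and that the jammed packing has a logarithmic singularity at contact, in every dimension $d\ge2$. The proofs rest on an envelope bound over the exclusion distance, which removes the need for explicit product densities. For CSMA we obtained the high-SIR outage probability and transmission capacity under general fading. The leading term holds for every stationary ergodic node distribution, while the second term is proved only for Poisson nodes. The true size of the error in Feder's law and the sign of $\gamma_1$ are not determined here.

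\appendices
\section{Saturated Shells and Small Holes}\label{app:geo}
The lemmas in this appendix and the next are used for both Theorem \ref{thm:feder} and Theorem \ref{thm:contact}. Throughout, $s$ is sufficiently large. The first lemma supplies the shells that Lemma \ref{lem:env} requires.

\begin{lemma}\label{lem:shell}
For every $q>0$ there is $k=k(d,q)$ with the following property. For each fixed $L_0\ge5$, with probability $1-O(s^{-q})$, for every $r\in J$ at least one of the shells $S_{L_0+20i}$, $0\le i<k$, is disjoint from $A^r_s$. Also, the probability that $D_{\Xi_s}<1$ throughout a given bounded set tends to $1$.
\end{lemma}
\begin{IEEEproof}
Let $M$ be the largest size of a separated subset of $B(5)$. Define times $\tau_0<\dots<\tau_{M+1}=s$ by $\tau_{j+1}=\tau_j^{2d(M+1)}$, and put $\xi_j=\tau_{j+1}^{-1/(2d)}=\tau_j^{-M-1}$. For $r'\in J$, call the origin \emph{bad for $r'$} if, for some $j\le M$, one of the following occurs:
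\begin{enumerate}
\item some point of $B(2)$ is at distance more than $\xi_j$ from $\Pi_{\tau_{j+1}}$;
\item some set $X\subset\Pi_{\tau_j}\cap B(5)$ of at most $M$ points satisfies
\begin{equation}\label{eq:crit}
\sup_{B(1)}D_X\ge r'-\xi_j,\qquad\sup_{B(2)}D_X\le r'+2\xi_j .
\end{equation}
\end{enumerate}
This event depends only on the arrivals in $B(5)$. Badness of any other point is defined by translation.

The first case has probability at most $C\xi_j^{-d}\exp(-c\tau_{j+1}^{1/2})$. For the second, view an $n$-point set as a vector in $\R^{dn}$. If $X$ and $\lambda X$ both satisfy \eqref{eq:crit} and $1\le\lambda\le2$, then $\lambda(r'-\xi_j)\le r'+2\xi_j$, so $\lambda\le1+6\xi_j$. On any ray of $\R^{dn}$, the solutions of \eqref{eq:crit} with norm in $[u,2u]$ therefore have length at most $12\xi_ju$. By polar coordinates, the solutions in $B(5)^n$ have volume $O(\xi_j)$. The second case thus has probability $O(\tau_j^M\xi_j)=O(1/\tau_j)$. Altogether the origin is bad with probability $O(s^{-\omega})$, uniformly in $r'$, where $\omega=\omega(d)>0$.

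Suppose that $|r-r'|\le1/s$ and that $D_{\Xi_s^r}\ge r$ somewhere in $B(1)$. We claim that the origin is bad for $r'$. At most $M$ points are ever accepted in $B(5)$, so none is accepted there during some interval $(\tau_j,\tau_{j+1}]$. Let $X=\Xi^r_{\tau_j}\cap B(5)$. Since $X\subset\Xi_s^r$, the first inequality in \eqref{eq:crit} holds. Unless the first case occurs, each point of $B(2)$ is within $\xi_j$ of a point of $\Pi_{\tau_{j+1}}$. That point is within $r$ of $\Xi^r_{\tau_{j+1}}\cap B(5)=X$. This gives the second inequality and proves the claim. Taking $r=r'=1$ proves the last assertion of the lemma.

Cover each shell by finitely many unit balls with centers in the shell. For fixed $r'$, the events that the different shells contain a bad center are independent. All $k$ of them occur with probability $O(s^{-\omega k})$. Take a union over a grid of $O(s)$ values of $r'$, and choose $k\ge(q+1)/\omega$.
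\end{IEEEproof}

For a set $T$ of $d+1$ affinely independent points, let $z_T$ and $r_T$ be its circumcenter and circumradius. Put $\zeta=\zeta(s)=s^{-p}$, with $p$ to be chosen. We call $\Pi_s$ \emph{regular} if the following conditions hold.
\begin{description}
\item[R.1] Every point of $B(s)$ is within $s^{-1/(2d)}$ of $\Pi_s$.
\item[R.2] All ancestors of $B(s)$ at time $s$ lie in $B(s^2)$.
\item[R.3] For all $(d+1)$-subsets $T\ne T'$ and all points $x\ne y$ of $\Pi_s\cap B(s^2)$, the numbers
\[
r_T^2-r_{T'}^2,\quad r_T^2-\|x-y\|^2,\quad r_T^2-1,\quad r_T^2-4,\quad\|z_T\|^2-\tfrac19
\]
have absolute value at least $\zeta$. So do the squared distances from $z_T$ to the facet hyperplanes of $T$, and so does $\|x-z_T\|^2-r_T^2$ if $x\notin T$.
\end{description}
We often use that $|u^2-w^2|\ge\zeta$, with $0\le u\le3$ and $w\ge0$, implies $|u-w|\ge\zeta/7$. For Theorem \ref{thm:contact} we need one more condition, which depends on $\delta\in(0,1)$.
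\begin{description}
\item[R.4] For all such $T$ and $x\notin T$, $\big|\|x-z_T\|^2-(1+\delta)^2r_T^2\big|\ge\zeta$.
\end{description}

\begin{lemma}\label{lem:reg}
There is $p=p(d)\ge1$ such that each of R.1--R.4 fails with probability $O(s^{-4d-6})$, uniformly in $\delta$.
\end{lemma}
\begin{IEEEproof}
The failure probabilities of R.1 and R.2 decay faster than any power of $s$, by a covering argument and by \eqref{eq:chain}.

By Cramer's rule, each quantity in R.3 is a rational function of the distinct points involved. Only finitely many such functions occur, and none vanishes identically. For $r_T^2-r_{T'}^2$, move a point of $T\setminus T'$ far away. For $r_T^2-\|x-y\|^2$, bring $x$ and $y$ together while $T$ keeps diameter at least $1$; this is possible since $d+1\ge3$. For the facet distances, take a regular simplex. The other cases are immediate.

On $B(s^2)$ the denominators are at most $s^C$ in absolute value. So a failure of R.3 makes a fixed nonzero polynomial at most $s^C\zeta$ in absolute value. For large $p$ this is impossible if the polynomial is constant. If its degree is $n\ge1$, choose a direction in which its top-degree part does not vanish. On each line in that direction it has the same nonzero leading coefficient, so the exceptional part of the line has length $O((s^C\zeta)^{1/n})$. By Fubini's theorem, the expected number of offending tuples is $O(s^{C'}\zeta^{c})$, with $C'$ and $c$ depending only on $d$. The same holds for R.4, uniformly in $\delta$, since the expression there is a monic quadratic in the first coordinate of $x$. Now take $p$ large.
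\end{IEEEproof}

\begin{lemma}\label{lem:shape}
Let $\Pi_s$ be regular and $X\subset\Pi_s$. Let $z\in B(s)$ be a local maximum of $D_X$ with $1\le D_X(z)\le3$. Then the points of $X$ nearest to $z$ form a $(d+1)$-set $T$, and $z=z_T$ is interior to its convex hull. Define
\[
N_T(e)=\max_{x\in T}\frac{\langle x-z_T,e\rangle}{r_T},\qquad v_T=|\{N_T<1\}|,\qquad
U_T(h)=\{D_X>r_T-h\}\cap B(z_T,\zeta/20).
\]
Then $\zeta\|e\|/3\le N_T(e)\le\|e\|$, so $c\le v_T\le C\zeta^{-d}$. For $\|e\|\le4\zeta^2$, the points of $X$ nearest to $z_T+e$ belong to $T$, and
\begin{equation}\label{eq:cone}
(1-6\zeta)N_T(e)\le r_T-D_X(z_T+e)\le N_T(e).
\end{equation}
For $0<h\le\zeta^3$,
\begin{equation}\label{eq:vol}
U_T(h)\subset B(z_T,4h/\zeta),\qquad|U_T(h)|=v_Th^d(1+O(\zeta)).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Suppose that a unit vector $e$ satisfies $\langle x-z,e\rangle\le0$ for every nearest point $x$. Then a small move along $e$ strictly increases $D_X$, which is impossible. So $z$ is interior to the convex hull of its nearest points. They include an affinely independent $(d+1)$-set $T$, and $z=z_T$. By R.3, all other points of $X$ are at distance at least $r_T+\zeta/7$ from $z$, and the convex hull of $T$ contains $B(z,\zeta)$. This gives the bounds on $N_T$.

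For $x\in T$,
\begin{equation}\label{eq:taylor}
0\le\|x-z-e\|-\Big(r_T-\frac{\langle x-z,e\rangle}{r_T}\Big)\le\frac{\|e\|^2}2 .
\end{equation}
If $\|e\|\le\zeta/20$, the points of $X\setminus T$ are farther than $r_T$ from $z+e$. Therefore
\[
N_T(e)\ge r_T-D_X(z+e)\ge N_T(e)-\|e\|^2/2\ge\zeta\|e\|/4 .
\]
This proves the inclusion in \eqref{eq:vol}. For $\|e\|\le4\zeta^2$ we have $\|e\|^2/2\le6\zeta N_T(e)$, which gives \eqref{eq:cone}. Thus $U_T(h)-z$ lies between $\{N_T<h\}$ and $\{N_T<h/(1-6\zeta)\}$, and the volume estimate follows.
\end{IEEEproof}

\section{Reduction to a Single Hole}\label{app:red}
Fix $L_0\ge5$. Take $k$ from Lemma \ref{lem:shell} with $q=4d+6$, and let $M$ be the largest size of a separated subset of $B(L_0+20k)$. Given $s$, define
\[
s_0<s_1<\dots<s_{M+1}=s,\qquad s_{j+1}=s_j^{6dp}.
\]
Write $\zeta_j=\zeta(s_j)$ and $\zeta=\zeta(s)$. Note that $s_{j+1}^{-1/(2d)}=\zeta_j^3$. Let $\mathcal G_s$ be the event that the shell property of Lemma \ref{lem:shell} holds at time $s_0$, and that $\Pi_{s_0},\dots,\Pi_{s_{M+1}}$ are all regular.

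On $\mathcal G_s$, let $\mathcal T$ be the family of $(d+1)$-sets $T\subset\Pi_s$ such that $1<r_T<2$, $z_T\in Q$, and $z_T$ is a local maximum of the distance to
\[
X_T=\Xi_s^{r_T}\cap B(L_0),
\]
with $T$ as its set of nearest points. The sets $U_T(h)$ are formed with $X=X_T$. Off $\mathcal G_s$, let $\mathcal T$ be empty. Note that $\mathcal T$ is determined by $\Pi_s$.

\begin{lemma}\label{lem:red}
Fix $\beta\ge4d$, and let $\zeta^{-\beta}\le t\le\zeta^{-2\beta}$. Let $f(r,X)$ be a bounded measurable function of $r\in J$ and of $X\cap B(L_0)$, for separated $X$, that vanishes when $Q\cap\{D_X>r\}$ is empty. Suppose that, for every separated $X$,
\begin{equation}\label{eq:Lambda}
\int_J|f(r,X)|\;\one\Big(|Q\cap\{D_X>r\}|\le\frac{\log^2t}t\Big)\,dr\le\Lambda .
\end{equation}
Then
\[
\int_J\E f(r,\Xi^r_t)\,dr=\E\sum_{T\in\mathcal T}\int_0^{\zeta^3}f(r_T-h,X_T)\,e^{-(t-s)|U_T(h)|}\,dh+O(\Lambda t^{-c}+t^{-3}).
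\]
The constants depend only on $d$, $L_0$, $\beta$ and $\sup|f|$.
\end{lemma}
\begin{IEEEproof}
\emph{Step 1: the complement of $\mathcal G_s$.}
Points are accepted in $Q$ at the nonincreasing rate $|A_u^r\cap Q|$, and the first of them leaves no free point in $Q$. Hence $\P(|A^r_t\cap Q|>w)\le e^{-tw}$. So in this step we may multiply $f$ by the indicator in \eqref{eq:Lambda}, at a cost $O(t^{-3})$.

The time $s_0$ is at least a fixed positive power of $t$. Apply Lemma \ref{lem:shell} at time $s_0$ again, with a larger $q$. It gives a fixed finite list of shells such that, outside an event of probability $O(t^{-3})$, for every $r$ one of them has no free point from time $s_0$ on.

By Lemmas \ref{lem:shell} and \ref{lem:reg}, the complement of $\mathcal G_s$ is a union of events $\mathcal E_0,\dots,\mathcal E_{M+1}$, where $\mathcal E_j$ is determined by $\Pi_{s_j}$ and has probability $O(s_j^{-4d-6})$. Apply Lemma \ref{lem:env}, starting at time $s_j$, to each $\mathcal E_j$ and each shell in the list. The total is at most
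\[
C\Lambda(\log t)^C\sum_js_j^{2d+2}s_j^{-2d-3}=O(\Lambda t^{-c}).
\]
The larger shells affect only the constant and the power of the logarithm. In particular, they do not change $M$ or the times $s_j$.

\emph{Step 2: on $\mathcal G_s$ there is at most one hole.}
Let $r\in J$ be such that $A_s^r$ meets $Q$; other values of $r$ contribute zero. Choose one of the original $k$ shells $S_L$ that has no free point at time $s_0$. For some $j\le M$, no point is accepted in $B(L_0+20k)$ during $(s_j,s_{j+1}]$. Write $D$ for the distance to $\Xi^r_{s_j}$. Every point of $\Pi_{s_{j+1}}$ is within $r$ of $\Xi^r_{s_{j+1}}$. So R.1 at time $s_{j+1}$ gives
\[
D\le r+\zeta_j^3\quad\text{on }B(L).
\]

On the boundary of each component of $A^r_{s_j}\cap B(L)$ we have $D\le r$. Each component therefore contains a local maximum of $D$, with value in $(r,r+\zeta_j^3]$. By Lemma \ref{lem:shape} and R.3 at time $s_j$, the values at two distinct such maxima would differ by at least $\zeta_j/7$. There is thus exactly one such maximum $z_T$, and exactly one component $U$. By \eqref{eq:vol}, $U\subset B(z_T,4\zeta_j^2)$.

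The next arrival in $U$ is accepted and leaves no free point in $B(L)$. Until then the configuration in $B(L+2)$ does not change. Since $A_s^r$ meets $Q$, this arrival comes after time $s$. Hence
\begin{equation}\label{eq:survive}
\E[f(r,\Xi^r_t)\mid\Pi_s]=f(r,\Xi^r_s)\,e^{-(t-s)|U|}.
\end{equation}

\emph{Step 3: integration over $r$.}
Let $h=r_T-r$. If $h\ge\zeta^3$, then $U$ contains $B(z_T,\zeta^3)$. Since $t\ge\zeta^{-4d}$, the right side of \eqref{eq:survive} is then $O(e^{-c/\zeta})=O(t^{-3})$.

Suppose that $h<\zeta^3$. Lemma \ref{lem:shape} at time $s$ shows that $U=U_T(h)\subset B(z_T,4\zeta^2)$. By R.3, $z_T$ is at distance at least $\zeta/7$ from $\partial Q$, and $r_T$ is at distance at least $\zeta/7$ from $1$ and $2$. So $U\subset Q$ and $1<r_T<2$. By R.2 and R.3, no distance between ancestors of $B(L_0)$ lies within $\zeta^3$ of $r_T$. So $\Xi_s^r\cap B(L_0)=X_T$, and $T\in\mathcal T$.

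Conversely, let $T\in\mathcal T$ and $0<h<\zeta^3$. The same facts show that $r=r_T-h$ lies in $J$ and that $\Xi^r_s\cap B(L_0)=X_T$. Then $z_T$ is a free local maximum in $Q$, so it is the unique one found in Step 2. The remaining values of $r$ thus correspond one-to-one to the pairs $(T,h)$, and for them
\begin{equation}\label{eq:onlyhole}
Q\cap\{D_{X_T}>r_T-h\}=U_T(h).
\end{equation}
Integrating \eqref{eq:survive} proves the lemma.
\end{IEEEproof}

\section{Proof of Theorem \ref{thm:feder}}\label{app:feder}
\emph{Convergence.}
Take $L_0=2L_G+5$ and $\beta=4d$. Extend $G$ by zero outside its domain, and put
\[
f(r,X)=r^{d-1}\int_Q\one(D_X(z)>r)\,G\Big(\frac{X-z}r\Big)\,dz .
\]
By stationarity and \eqref{eq:scale},
\[
\int_J\E f(r,\Xi_t^r)\,dr=|Q|\int_1^2r^{d-1}\phi_G(r^dt)\,dr=\frac{|Q|}{d\cdot t}\int_t^{2^dt}\phi_G(u)\,du .
\]
The function $D_X$ is $1$-Lipschitz. So if $r=\sup_QD_X-h$ with $h>0$, then $|Q\cap\{D_X>r\}|\ge c\min\{h,1\}^d$. For small $w$, this volume therefore lies in $(0,w]$ only for $r$ in an interval of length $O(w^{1/d})$. Hence \eqref{eq:Lambda} holds with $\Lambda=C(t^{-1}\log^2t)^{1+1/d}$.

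Let $G_T=G((X_T-z_T)/r_T)$. By \eqref{eq:onlyhole}, \eqref{eq:vol} and the Lipschitz property of $G$,
\[
f(r_T-h,X_T)=|U_T(h)|\,\big(r_T^{d-1}G_T+O(\zeta)\big).
\]
Since $s/t\le\zeta$ and $t\zeta^{3d}\ge1/\zeta$, \eqref{eq:vol} also gives
\[
\int_0^{\zeta^3}|U_T(h)|\,e^{-(t-s)|U_T(h)|}\,dh=\frac{\Gamma(1+1/d)}{d}\,v_T^{-1/d}\,t^{-1-1/d}\,(1+O(\zeta)).
\]
Define
\[
F_G(t)=t^{1/d}\int_t^{2^dt}\phi_G(u)\,du,\qquad
K_s(G)=\frac{\Gamma(1+1/d)}{|Q|}\,\E\sum_{T\in\mathcal T}r_T^{d-1}v_T^{-1/d}G_T .
\]
Lemma \ref{lem:red} now yields
\begin{equation}\label{eq:F}
F_G(t)=K_s(G)+O(\zeta K_s(1))+O(t^{-c}),\qquad\zeta^{-\beta}\le t\le\zeta^{-2\beta}.
\end{equation}
The same holds for the statistic $1$, with the same $L_0$.

Given a large $t$, choose $s$ with $t=\zeta^{-\beta}$. Then \eqref{eq:F} gives $K_s(1)\le2F_1(t)+1$, and therefore
\[
|F_G(t')-F_G(t)|\le Ct^{-c}(1+F_1(t)),\qquad t\le t'\le t^2 .
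\]
Iterate this along $t,t^2,t^4,\dots$. With $G=1$ it shows that $F_1$ is bounded. For general $G$ it then shows that $F_G(t)=F_G(\infty)+O(t^{-c})$ for a finite limit $F_G(\infty)$. Finally,
\[
\int_t^\infty\phi_G(u)\,du=t^{-1/d}\sum_{n\ge0}2^{-n}F_G(2^{dn}t)=2F_G(\infty)\,t^{-1/d}+O(t^{-1/d-c}).
\]
So $b_G=2F_G(\infty)$.

\emph{Positivity of $b_1$.}
Take a maximal set with mutual distances at least $1$ in the torus $\R^d/100\mathbb Z^d$, and lift it to a periodic set $Y$. By maximality, $\max D_Y<1$. Perturb the points of the torus slightly, so that $\max D_Y$ stays below both $1$ and the minimum distance. We can also arrange that, within any ball of radius $10$, all $(d+1)$-subsets are affinely independent and have different circumradii.

Translate and dilate $Y$ so that $\max D_Y=D_Y(o)=1$. Then $Y$ is separated. By the first argument in the proof of Lemma \ref{lem:shape}, exactly $d+1$ points $x_0,\dots,x_d$ of $Y$ lie on the unit sphere, and $o$ is interior to their convex hull. Also $D_Y<1$ on $\overline{B(1)}\setminus\{o\}$, because a second maximum would give two equal circumradii.

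Consider the sets $Y'$ obtained by moving each point of $Y\cap B(3)$ by less than a small fixed amount, subject to $1<\|x_i'\|<1+h$ for $0\le i\le d$. They are separated and satisfy $D_{Y'}(o)>1$. As in \eqref{eq:taylor}, there is a fixed $c_1\in(0,1)$ such that
\[
D_{Y'}(e)\le1+h-c_1\|e\|+\|e\|^2 .
\]
If the allowed moves are small enough, compactness gives $D_{Y'}(e)<1$ for $c_1/2\le\|e\|\le1$. Hence the free part of $\overline{B(1)}$ lies in $B(2h/c_1)$.

For small $h$, the probability that $\Pi_1\cap B(5)$ is such a set is at least $ch^{d+1}$. All its points are then accepted, and $o$ stays free as long as there is no arrival in $B(2h/c_1)$. Taking $h=t^{-1/d}$ gives $\phi_1(t)\ge ct^{-1-1/d}$. Thus $b_1>0$.

The asymptotic formula for $\phi_1(t)=\P(o\in A_t)$ follows from that for its integral, because $\phi_1$ is nonincreasing.\hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:contact}}\label{app:contact}
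Take $L_0=5$ and any $\beta\ge4d$. For $0<\delta<1$, put
\[
f(r,X)=r^d\sum_{y\in X}\mathrm{area}\big(\partial B(y,(1+\delta)r)\cap Q\cap\{D_X>r\}\big).
\]
Only boundedly many $y$ contribute, so $f$ is bounded uniformly in $\delta$. Write $r_y(z)=\|z-y\|/(1+\delta)$. For any function $\psi\ge0$ that vanishes outside $J$, polar coordinates give
\begin{equation}\label{eq:polar}
\int f(r,X)\psi(r)\,dr=\frac1{1+\delta}\sum_{y\in X}\int_Q\one\big(D_X(z)>r_y(z)\big)\,r_y(z)^d\,\psi(r_y(z))\,dz .
\end{equation}
Let $\psi$ be the indicator in \eqref{eq:Lambda}. The points $z$ that contribute then lie in a nested union of sets of volume at most $t^{-1}\log^2t$. So \eqref{eq:Lambda} holds with $\Lambda=Ct^{-1}\log^2t$.

By \eqref{eq:scale}, $\E f(r,\Xi^r_t)=|Q|\,r^{d-1}\sigma_{r^dt}(\delta)$. Lemma \ref{lem:red} therefore gives, uniformly in $\delta$,
\begin{equation}\label{eq:P}
P(t,\delta):=\int_t^{2^dt}\sigma_u(\delta)\,du=\frac d{|Q|}\,\E\sum_{T\in\mathcal T}P_T+O(t^{-c}),
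\end{equation}
where
\[
P_T=t\int_0^{\zeta^3}f(r_T-h,X_T)\,e^{-(t-s)|U_T(h)|}\,dh .
\]
We evaluate $P_T$ by \eqref{eq:polar}, with $z=z_T+e$ and $h=r_T-r_y(z)$.

\emph{A general bound.}
A contributing $z$ lies in $U_T(h)$, so $h\ge N_T(e)/2$ by \eqref{eq:cone}. The integrand is thus at most $C\exp(-ctv_TN_T(e)^d)$. Since $|\{N_T<u\}|=v_Tu^d$, this gives $P_T\le C$, with $C=C(d)$.

All members of $\mathcal T$ are subsets of $\Pi_s\cap B(3)$, so their number has second moment $O(s^{2d+2})$. By Lemma \ref{lem:reg} and the Cauchy--Schwarz inequality, the failure of R.4 contributes $O(1/s)=O(t^{-c})$ to the expected sum over $\mathcal T$ of any bounded quantity. Under R.4, only the points $y\in T$ contribute to $P_T$. Indeed, a contributing $y$ satisfies $\|y-z_T\|=(1+\delta)r_T+O(\zeta^2)$. We assume R.4 in the next two cases.

\emph{The case $\delta t^{1/d}\ge\zeta^{-2}$.}
If $y\in T$ contributes, then $(1+\delta)(r_T-h)\le r_T+4h/\zeta$ by \eqref{eq:vol}. So $h\ge\delta\zeta/5$, and $P_T=O(te^{-c/\zeta})$.

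\emph{The case $\delta t^{1/d}\le\zeta^{d+1}$.}
Suppose first that $y\in T$ contributes at $z$ but is not nearest to $z$. Then $\|z-y\|<(1+\delta)D_{X_T}(z)$. As $T$ is separated, $z$ lies within $C\delta$ of the bisecting hyperplane of two points of $T$. The integrand is at most $C\exp(-ct\zeta^d\|e\|^d)$. These terms therefore add at most
\[
Ct\,\delta\,(t^{1/d}\zeta)^{-(d-1)}=O(\zeta)
\]
to $P_T$. For the nearest $y$, the indicator in \eqref{eq:polar} equals $1$, and $h=N_T(e)(1+O(\zeta))+O(\delta)$. Substitute $u=(tv_T)^{1/d}N_T(e)$, and note that $(tv_T)^{1/d}\delta=O(\zeta)$. The restriction $h<\zeta^3$ removes only an exponentially small tail. Hence
\[
P_T=r_T^d\,(1+O(\zeta))\int_0^\infty d\,u^{d-1}e^{-u^d}\,du=r_T^d\,(1+O(\zeta)).
\]

\emph{Summation over scales.}
Let $n_s=\frac d{|Q|}\E\sum_{T\in\mathcal T}r_T^d$. It depends on neither $\delta$ nor $\beta$. We have shown that, for $\zeta^{-\beta}\le t\le\zeta^{-2\beta}$,
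\begin{equation}\label{eq:cases}
P(t,\delta)=O(t^{-c})+
\begin{cases}
n_s(1+O(\zeta)), & \delta t^{1/d}\le\zeta^{d+1},\\
0, & \delta t^{1/d}\ge\zeta^{-2},\\
O(n_s), & \text{otherwise},
\end{cases}
\end{equation}
where the constant in $O(n_s)$ depends only on $d$.

If $s\le s'\le s^2$, the time $t=\zeta(s')^{-\beta}$ is admissible for both $s$ and $s'$. Taking $\delta$ small in \eqref{eq:cases} gives $|n_{s'}-n_s|\le Cs^{-c}(1+n_s)$. As before, $n_s$ converges to a finite limit $n_\infty$. Since $v_T\ge c$, we have $n_s\ge cK_s(1)$. By \eqref{eq:F} with $L_0=5$, $K_s(1)\to b_1/2>0$. So $n_\infty>0$.

Now sum \eqref{eq:cases} over $t=2^{dj}$ for large $j$, choosing $s$ so that $\zeta=t^{-1/\beta}$. The first case applies for $j\le\log_2(1/\delta)/(1+d(d+1)/\beta)$, and the second for $j\ge\log_2(1/\delta)/(1-2d/\beta)$. The errors $O(t^{-c})$ are summable. Bounded times contribute $O(1)$, because $\sigma_t(\delta)$ is bounded. Therefore
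\[
\limsup_{\delta\downarrow0}\Big|\frac1{\log_2(1/\delta)}\int_0^\infty\sigma_t(\delta)\,dt-n_\infty\Big|\le\frac{C(d)\,n_\infty}\beta .
\]
Let $\beta\to\infty$ and use \eqref{eq:rho2}. This proves the theorem, with $b_{\rm c}=2n_\infty/(d|B(1)|\log2)$.\hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:outage}}\label{app:outage}
\emph{Reduction to a moment.}
Under the reduced Palm measure, let $X=\Phi_a/a$. Then $X\cup\{o\}$ is separated, so $\sum_{x\in X}\|x\|^{-\alpha}\le C$. By A.2 and Minkowski's inequality, the sum $\sum_x\mathtt H_x\|x\|^{-\alpha}$ has a moment of order $\nu+1$ that is bounded uniformly in $X$. For both path loss functions, uniformly in $\|x\|\ge1$,
\[
a^\alpha\ell(ax-Re)=\|x\|^{-\alpha}\Big(1+\frac{\alpha R}a\,\frac{\langle x,e\rangle}{\|x\|^2}+O(a^{-2})\Big).
\]
In $(a^\alpha\mathtt I)^\nu$, the term of order $1/a$ is odd in $e$ and has mean zero. Condition A.1 implies $|\P(\mathtt W\le x)-c_0x^\nu|\le Cx^{\nu+1}$ for all $x\ge0$. Since $\alpha>2$, we obtain
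\begin{equation}\label{eq:out}
1-\Ps=c_0\Big(\frac\theta{\ell(R)}\Big)^\nu a^{-\alpha\nu}\Big(\E^{!o}g(\Phi_a/a)+O(a^{-2})\Big).
\end{equation}

\emph{Poisson nodes.}
The expansion of $\eta$ follows from \eqref{eq:csma} and Theorem \ref{thm:feder}. For $y\in X$, write $g_y(X)=g((X\setminus\{y\})-y)$. Let $m(t)=\rho(t)\,\E^{!o}g(\Xi_t)$, which is the mean sum of $g_y(\Xi_t)$ per unit area. Adding a point at $o$ increases this sum by
\[
G(X)=g(X)+\sum_{y\in X}\big[g_y(X\cup\{o\})-g_y(X)\big].
\]
Points are accepted at unit rate in the free set, so stationarity gives $m(t)=\int_0^t\phi_G$. By monotone convergence, $m(\infty)=\rho_\infty\bar g$.

The term indexed by $y$ is $O(\|y\|^{-\alpha})$, so $G$ is bounded. Replace $\|x\|^{-\alpha}$ by $(\|x\|^{-\alpha}-L^{-\alpha})^+$ in the definition of $g$. This changes $g$ by $O(L^{2-\alpha})$, and turns $G$ into a local statistic $G_L$. The term indexed by $y$ changes by $O(\min\{\|y\|^{-\alpha},L^{2-\alpha}\})$, so $G_L\to G$ uniformly. By Theorem \ref{thm:feder},
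\[
t^{1/2}\int_t^\infty|\phi_G-\phi_{G_L}|\le C\sup|G-G_L| .
\]
Hence $b_*=\lim_{L\to\infty}b_{G_L}$ exists, and $m(t)=\rho_\infty\bar g-b_*t^{-1/2}+o(t^{-1/2})$.

Put $t=a^2$ in \eqref{eq:out}, and use $a^{-\alpha\nu}=(\eta/\rho(t))^\kappa$ and $1/a\sim(\eta/\rho_\infty)^{1/2}$. This proves part 2, with
\begin{equation}\label{eq:gamma1}
\gamma_1=\rho_\infty^{-3/2}\Big((1+\kappa)\,b_1-\frac{b_*}{\bar g}\Big).
\end{equation}

\emph{General nodes.}
Map a node $x$ with back-off time $u$ to the arrival $(x/a,a^2u)$. The arrivals up to a fixed time $\tau$ form an independent thinning of $\Phi/a$, with retention probability $\tau/a^2$ and uniform arrival times. By the ergodic theorem, $a^{-2}$ times the counting measure of $\Phi/a$ converges in probability to Lebesgue measure. By the Poisson limit theorem for thinnings \cite{DVJ}, the arrivals in any window $B(L')\times(0,\tau]$ converge in law to those of $\Pi$.

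Fix $L$, and let $\mathcal O$ be the following event for the arrivals in this window:
\begin{enumerate}
\item no chain leads from $B(L')\setminus B(L'-2)$ to $B(L+1)$;
\item when the acceptance rule is applied to these arrivals alone, the open unit discs around the accepted points cover $\overline{B(L)}$.
\end{enumerate}
On $\mathcal O$, the window determines $(\Phi_a/a)\cap B(L)$. The first condition excludes any influence from outside, and the second blocks all later arrivals in $B(L)$.

For $\Pi$, the probability of $\mathcal O$ can be made arbitrarily close to $1$ by choosing first $\tau$ and then $L'$ large. This follows from Lemma \ref{lem:shell} and \eqref{eq:chain}. For almost every Poisson configuration, a small perturbation changes neither the acceptance decisions nor the occurrence of $\mathcal O$, if $\mathcal O$ occurs. It follows that $\Phi_a/a$ converges in law to $\Xi_\infty$ on bounded windows.

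Let $\chi$ be a continuous probability density with compact support. Then
\[
a^2\eta=\E\sum_{y\in\Phi_a/a}\chi(y),\qquad
a^2\eta\;\E^{!o}g(\Phi_a/a)=\E\sum_{y\in\Phi_a/a}\chi(y)\,g_y(\Phi_a/a).
\]
On separated sets, the first sum is a bounded, continuous, local function. The second is a uniform limit of such functions, by the truncation above. So $a^2\eta\to\rho_\infty$ and $\E^{!o}g(\Phi_a/a)\to\bar g$. Together with \eqref{eq:out}, this proves part 1.\hfill$\blacksquare$

\end{document}
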